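\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\ey}{\mathbf y}
\newcommand{\Min}{\mathfrak M}
\newcommand{\Cont}{\mathfrak C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Linear chains and global continuation]{$N$-Body Choreographies:\\ Linear Chains and Global Continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Equal masses that attract each other by Newton's law can follow one another around a single closed curve. Among these choreographies are the linear chains, whose curve is a planar row of loops. They include the circle, the figure-eight and the super-eight, and their number grows exponentially with the number $N$ of bodies.

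Computations of Chenciner and F\'ejoz suggest that chains are linked by families of spatial solutions which are periodic in a rotating frame. Yu studied the action minimizers for each speed of the frame, and asked whether a continuous family can be obtained. So far such a connection has been established for three bodies, with the help of a computer.

We prove that, for every $N\ge3$ and every type of chain, a connected family of solutions leads from a chain of that type to a chain of the dual type. Members that leave the horizontal plane have no collisions, and the others have at worst regularized binary collisions. The family is compact for all but an exponentially small fraction of the types. We also connect the regular $N$-gon to a non-trivial chain for every $N$, and the square to a super-eight without any collision. The main tool is a non-local maximum principle on a tile of the time circle, modelled on that of Buttensch\"on and Hillen for cell adhesion.
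\end{abstract}

\maketitle

\section{Introduction}

Periodic orbits of the $N$-body problem come in families, and a family can join orbits that look unrelated. Following a family far from its origin is difficult, because bodies may collide or escape on the way. Here we show that a monotonicity property, which survives along the whole family, controls both dangers for a large class of orbits.

\subsection{Choreographies in Celestial Mechanics}
A \emph{choreography} is a solution in which $N$ equal masses travel along one closed curve at equal time intervals. The oldest example is the rotating regular polygon. The three-body figure-eight was found numerically by Moore \cite{Moore} and constructed by Chenciner and Montgomery \cite{CM}. Gerver's four-body super-eight, which has three loops, followed soon after, together with many other \emph{linear chains} \cite{CGMS}. The super-eight was proved to exist in \cite{KZ} and \cite{Shi}. Yu \cite{Yu1} constructed chains for all $N$, one for each \emph{type} $\xi\in\{\pm1\}^{N-1}$. The type records on which side of the chain's axis a body lies at $N-1$ equally spaced times.

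\subsection{Prior Work on Families of Choreographies}
Marchal \cite{Mar} conjectured that the Lagrange triangle can be deformed into the figure-eight through spatial solutions that are choreographies in a rotating frame. This was proved with computer assistance in \cite{CGHLM}, and uniqueness of the minimizing three-body eight is the subject of the recent preprint \cite{Eight}.

For more bodies, Chenciner and F\'ejoz \cite{CF} constructed the families that leave the polygon in the vertical direction. They followed some of them numerically to linear chains; see also \cite{CDG,CGLM}. They also observed that minimization under symmetry alone cannot reach these chains. Garc\'ia-Azpeitia and Ize \cite{GI} obtained global branches from the polygon. Their alternatives allow a branch to end in a collision, and do not identify its end.

The closest work to ours is that of Yu \cite{Yu2}. He minimizes the action among loops of type $\xi$ in a frame of speed $\omega\in[0,N]$. At $\omega=0$ and $\omega=N$ the minimizers are planar chains, of different types. In between, collisions of minimizers are binary and occur only for horizontal motions. Each $\omega$ is treated separately, so that nothing links the minimizers to each other. His Question~(IV) asks whether some kind of continuity can be established. The mountain pass solutions of \cite{MP} are not known to form a continuous family either.

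\subsection{Choreographies as a Non-local Problem}
A choreography solves a single equation on the time circle, in which the unknown is coupled to its own shifts. Buttensch\"on and Hillen \cite{BH} met such an equation in a model of cell adhesion. They use symmetry to fix the extrema of a solution and to fold the non-local term onto one tile of the circle. On the tile, an open-and-closed argument gives a \emph{non-local maximum principle}, and so monotonicity persists along global branches.

We apply this idea to the height of the bodies. The weights of our non-local term are the inverse cubes of the mutual distances, and the maximum principle has to tolerate their blow-up. In return it gives information on collisions.

Further ingredients come from earlier work. The types, and the use of a monotone rearrangement of one coordinate, are due to Yu \cite{Yu1,Yu2}. Convexity of the potential in the squared distances was exploited in \cite{CD,BT}. Counting conjugate points on a near-collision orbit is Tanaka's method \cite{Tan}. The reduction to finitely many variables follows Morse's broken geodesics.

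\subsection{Outline of the Main Results}
We address three questions.
\begin{enumerate}
\item Are chains at $\omega=0$ and $\omega=N$ joined by a connected set of solutions?
\item Where can such a set meet a collision?
\item Is the polygon connected to a chain when $N$ is even, so that there is no figure-eight?
\end{enumerate}
Section~\ref{s:pre} fixes the terminology. Section~\ref{s:basic} contains the maximum principle and the a-priori estimates, and Section~\ref{s:red} reduces the problem to $N-1$ variables. Sections~\ref{s:global} and~\ref{s:poly} prove the following result, in which $\xi^*_n=(-1)^{n+1}\xi_n$ is the \emph{dual type}.

\begin{theorem}\label{t:main}
Let $N\ge3$.
\begin{enumerate}
\item For each of the $2^{N-1}$ types $\xi$, a connected family of solutions joins a linear chain of type $\xi$ at $\omega=0$ to one of type $\xi^*$ at $\omega=N$. Its non-horizontal members are collision-free, and its horizontal members have at worst regularized binary collisions. It is compact unless $\xi$ is one of at most $N2^{N/2}$ resonant types, for which it may pass through infinity at integer values of $\omega$.
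\item A compact family of this kind joins a rotating regular $N$-gon to a linear chain that is not a rotating regular polygon.
\item For $N=4$, a compact collision-free family joins a rotating square to a chain with the type and the symmetries of the super-eight.
\end{enumerate}
\end{theorem}

Part (1) supplies the connection sought in \cite{Yu2}. We do not claim that the global minimizers themselves depend continuously on $\omega$. Our solutions minimize the action once $N-1$ values are prescribed, a property shared by Yu's minimizers.

\section{Preliminaries}\label{s:pre}

\subsection{Derivation of the non-local equation}
Fix $N\ge3$, and put $T=\pi/N$ and $\tau=2T$. We identify $\R^3$ with $\mathbb C\times\R$, and $\ey=(i,0)$ is the unit vector of the $y$-axis. A $2\pi$-periodic loop $u=(w,z)$, with $w=x+iy$, and a number $\omega\in[0,N]$ define a motion of $N$ unit masses,
\[
q_j(t)=\bigl(e^{-i\omega t}w(t+j\tau),\,z(t+j\tau)\bigr),\qquad j=0,\dots,N-1 .
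\]
We call it \emph{horizontal} if $z\equiv0$. Write
\[
\delta_j\varphi(t)=\varphi(t+j\tau)-\varphi(t),\qquad r_j=|\delta_ju|,\qquad k_j=r_j^{-3}.
\]
Unless stated otherwise, sums over $j$ run from $1$ to $N-1$, and integrals extend over one period. Newton's equations become
\begin{equation}\label{e:eq}
(\partial_t-i\omega)^2w=\sum_jk_j\,\delta_jw,\qquad z''=\sum_jk_j\,\delta_jz .
\end{equation}
Let $X$ be the space of $2\pi$-periodic $H^1$ loops that satisfy
\begin{itemize}
\item[\textbf{(S1)}] $w(-t)=\overline{w(t)}$ and $z(-t)=z(t)$,
\item[\textbf{(S2)}] $\sum_{j=0}^{N-1}u(t+j\tau)=0$, that is, $u$ has no Fourier modes in $N\Z$.
\end{itemize}
The action per body is $\A_\omega=\frac12E_\omega+V$, where
\[
E_\omega(u)=\int|w'-i\omega w|^2+z'^2,\qquad V(u)=\frac12\sum_j\int\frac1{r_j}.
\]
With the weights $k_j$ of a given loop $u$ we define the quadratic forms
\[
B_u(\varphi)=\frac12\sum_j\int k_j|\delta_j\varphi|^2,\qquad
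Q_u(\varphi)=\int\varphi'^2-B_u(\varphi),\qquad
\bQ_u(v)=E_\omega(v)-B_u(v).
\]
Here $Q_u$ acts on real functions and $\bQ_u$ on loops. The same letters denote the bilinear forms. If $u$ is collision-free, then $D\A_\omega(u)v=\bQ_u(u,v)$, and such critical points in $X$ solve \eqref{e:eq} by symmetric criticality. The tangent line of the strictly convex function $a\mapsto a^{-1/2}$ at $a=r_j^2$ gives
\begin{equation}\label{e:cal}
\A_\omega(v)\ge\A_\omega(u)+\tfrac12\bigl(\bQ_u(v)-\bQ_u(u)\bigr),
\end{equation}
with equality only if $u$ and $v$ have the same distances $r_j$.

\subsection{Nodes, types and chains}
The \emph{nodes} are the times $t_n=nT$, $1\le n\le N-1$, and the \emph{node vector} $\eta(u)$ has entries $\eta_n=y(t_n)$. For a type $\xi$ let $O_\xi=\{\eta:\xi_n\eta_n>0\text{ for all }n\}$.

The bodies at $u(t_n)$ and $u(-t_n)$ are mirror images of each other. In suitable inertial axes, their relative position a time $s$ later is
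\begin{equation}\label{e:rho}
\rho(s)=\bigl(e^{-i\omega s}[w(t_n+s)-w(s-t_n)],\ z(t_n+s)-z(t_n-s)\bigr).
\end{equation}
Its $y$-component is even in $s$, the other two are odd, and $\rho(0)=2\eta_n\ey$.

\begin{definition}
A loop $u\in X$ has a \emph{bounce} at $t_n$ if the centre of mass of this pair is $C^1$ near $s=0$ and
\[
\rho(s)=\pm(3|s|)^{2/3}\bigl(\ey+o(1)\bigr)\qquad\text{as }s\to0 .
\]
We call $(\omega,u)$ a \emph{solution} if all collisions of $u$ are bounces and \eqref{e:eq} holds away from them.
\end{definition}

By symmetry, a bouncing pair leaves in the direction from which it came, with the same Kepler energy. This is the usual regularization of a binary collision.

\begin{definition}
A \emph{linear chain of type $\xi$} is a collision-free solution $(0,u)$ with $\eta(u)\in O_\xi$ and $(x,z)=\zeta\,(\cos\theta,\sin\theta)$, where $\theta$ is constant and $\zeta'<0$ on $(0,\pi)$.
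\end{definition}

These are the properties of the chains in \cite{Yu1,Yu2}. The curve is planar, and each sign change of $\xi$ forces it to cross itself on its axis.

The map $(\omega,w,z)\mapsto(N-\omega,e^{iNt}\overline w,z)$ preserves $X$, $E$ and all $r_j$, and replaces the motion by its mirror image. It changes the type $\xi$ into $\xi^*$. We call it \emph{duality}. A solution $(N,u)$ is called a linear chain of type $\xi^*$ if its dual is one.

\begin{lemma}\label{l:coer}
There is $C$ such that $\|u\|_{H^1}^2\le C\bigl(E_\omega(u)+|\eta(u)|^2\bigr)$ for all $u\in X$ and $\omega\in[0,N]$.
\end{lemma}

\begin{proof}
We have $w=\sum_{l\notin N\Z}c_le^{ilt}$ with real $c_l$. The form $E_\omega$ controls $z$ and all modes with $|l-\omega|\ge\frac12$. At most one mode remains, and it has $0<l<N$. Since $\sin lT\ne0$, it is controlled by $\eta_1$ and the other modes.
\end{proof}

We give loops the uniform norm and embed them in the unit ball by $u\mapsto u/(1+\|u\|_\infty)$. By Lemma~\ref{l:coer}, the pairs $(\omega,u)$ with $E_\omega(u)\le M$ then form a precompact set. A limit point on the unit sphere has $E_\omega=0$. Hence it is one of the \emph{points at infinity}
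\[
(\omega,w,z)=(l,\pm e^{ilt},0),\qquad 0<l<N .
\]
Loops with node vector in $O_\xi$ can approach such a point only if $\pm\xi_n\sin(lnT)\ge0$ for all $n$. In that case we call $\xi$ \emph{resonant} at $l$. Exactly $\gcd(l,N)-1$ of these sines vanish, so there are at most $\sum_l2^{\gcd(l,N)}\le N2^{N/2}$ resonant types.

\begin{definition}
A \emph{family} is a compact connected set of solutions $(\omega,u)$. An \emph{extended family} is a compact connected set, in the embedding above, of solutions and points at infinity.
\end{definition}

\subsection{Abstract continuation theory}
A \emph{continuum} is a compact connected set. We use two known results on the Brouwer degree.

\begin{theorem}[\cite{Am}]\label{t:amann}
Let $G\in C^1(\R^d)$. If $G(\sigma)\to\infty$ as $|\sigma|\to\infty$ and the critical set of $G$ is compact, then $\deg(\nabla G,U,0)=1$ for all large balls $U$. The same holds for small balls around a local minimum that is an isolated critical point.
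\end{theorem}

\begin{theorem}[\cite{LS,Rab}]\label{t:ls}
Let $H:[0,N]\times\R^d\to\R^d$ be continuous, with compact zero set. Let $U\subset\R^d$ be bounded and open, with $H(0,\cdot)\ne0$ on $\partial U$ and $\deg(H(0,\cdot),U,0)\ne0$. Then some continuum of zeros meets both $\{0\}\times U$ and $(\{0\}\times(\R^d\setminus U))\cup(\{N\}\times\R^d)$.
\end{theorem}

We also need two facts on continua \cite{Nad}. In a compact metric space, every sequence of continua has a subsequence that converges to a continuum in the Hausdorff metric. If $K$ is a proper closed subset of a continuum, then every component of $K$ meets the boundary of $K$.

\section{Basic Properties}\label{s:basic}

In this section we study loops for which the vertical equation in \eqref{e:eq} has a non-negative quadratic form. Test functions are real, $2\pi$-periodic and of class $H^1$.

\begin{definition}
A loop $u\in X$ is \emph{vertically stable} if $r_j>0$ almost everywhere and $Q_u(\varphi)\ge0$ for all even $\varphi$. A non-constant even $\varphi$ with $Q_u(\varphi)=0$ is then called a \emph{null function}.
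\end{definition}

A null function satisfies $Q_u(\varphi,\chi)=0$ for all even $\chi$, by the Cauchy--Schwarz inequality.

\subsection{Folding onto a tile}
An even function is determined by its values on the \emph{tile} $[0,\pi]$, and monotonicity will always refer to the tile. The representative of $t$ in the tile is $R(t)=\dist(t,2\pi\Z)$. Let $I_j(t)$ be the interval with endpoints $R(t)$ and $R(t+j\tau)$. For even $\varphi$,
\begin{equation}\label{e:fold}
|\delta_j\varphi(t)|=\Bigl|\int_{I_j(t)}\varphi'\Bigr| .
\end{equation}
The interval $I_j(t)$ is a point exactly when $t\in S_j:=-jT+\pi\Z$. Near such a time $t_0$ it is centred at a node and has length $2|t-t_0|$. The two values of $r_j$ on $S_j$ are $2|\eta_j|$ and $2|\eta_{N-j}|$.

Every $\sigma\in(0,\pi)$ is interior to some $I_1(t)$. If $\sigma<\pi-T$, take $t$ slightly below $\sigma$. If $\sigma>T$, take $t+\tau$ slightly above $\sigma$.

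\subsection{A non-local maximum principle}

\begin{proposition}\label{p:mp}
Let $u$ be vertically stable. Let $\varphi$ be even and non-constant, and suppose that $Q_u(\varphi,\chi)\ge0$ for every even non-increasing $\chi$. Then $\varphi$ is strictly monotone, and $|\varphi'|$ is essentially bounded away from zero on compact subsets of $(0,\pi)$.

In particular this holds for null functions. A null function is unique up to a factor and an additive constant.
\end{proposition}

\begin{proof}
Let $\tilde\varphi$ be even with $\tilde\varphi'=-|\varphi'|$ on the tile. By \eqref{e:fold} we have $|\delta_j\tilde\varphi|\ge|\delta_j\varphi|$, and so $Q_u(\tilde\varphi)\le Q_u(\varphi)$. On the other hand $\tilde\varphi-\varphi$ is non-increasing, so that
\[
Q_u(\tilde\varphi)=Q_u(\varphi)+2Q_u(\varphi,\tilde\varphi-\varphi)+Q_u(\tilde\varphi-\varphi)\ge Q_u(\varphi).
\]
Equality has two consequences. First, $|\delta_1\tilde\varphi|=|\delta_1\varphi|$, so $\var\varphi'$ does not change sign on any $I_1(t)$. Second, $Q_u(\tilde\varphi-\varphi)=0$, so $Q_u(\tilde\varphi,\chi)=Q_u(\varphi,\chi)\ge0$ for non-increasing $\chi$.

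For such $\chi$ all products $\delta_j\tilde\varphi\,\delta_j\chi$ are non-negative. We keep only $j=1$ and use $k_1\ge c_0>0$. By \eqref{e:fold} and Fubini's theorem,
\[
\int_0^\pi|\varphi'|\,|\chi'|\ge\int_0^\pi\Phi\,|\chi'|,\qquad
\Phi(\sigma):=\frac{c_0}4\int\mathbf 1_{I_1(t)}(\sigma)\,|\delta_1\tilde\varphi(t)|\,dt .
\]
Thus $|\varphi'|\ge\Phi\ge0$ almost everywhere. Let $Z$ be the zero set of $\Phi$ in $(0,\pi)$.

\smallskip\noindent\textbf{$Z$ is closed.} A given $\sigma$ is an endpoint of $I_1(t)$ for only finitely many $t$ in a period. Hence $\Phi$ is continuous by dominated convergence.

\smallskip\noindent\textbf{$Z$ is open.} Let $\sigma\in Z$ be interior to $I_1(t)$. This remains true for nearby $t$, so $\delta_1\tilde\varphi(t)=0$. Then $\varphi'=0$ on $I_1(t)$, and therefore $\Phi=0$ near $\sigma$.

\smallskip
The last argument also shows that $\varphi'$ vanishes near every point of $Z$. As $\varphi$ is not constant, $Z\ne(0,\pi)$, and so $Z$ is empty. The sign of $\varphi'$ is now locally constant, hence constant. Finally, a combination of two null functions that takes equal values at $0$ and $\pi$ cannot be strictly monotone, so it is constant.
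\end{proof}

\subsection{A-priori estimates}

\begin{lemma}\label{l:est}
Let $u$ be vertically stable.
\begin{enumerate}
\item $V(u)\le C_N$, and the functions $1/r_j$ are uniformly integrable over all such $u$.
\item If $E_\omega(u)\le M$ and $\dist(t,S_j)\ge d>0$, then $r_j(t)\ge c(N,M,d)>0$.
\item At every node, the function \eqref{e:rho} satisfies $\int_0^{T/2}\psi'^2\ge\int_0^{T/2}2\psi^2|\rho|^{-3}$ for all $\psi\in H^1_0(0,T/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi_*$ be even with $\varphi_*'=\dist(t,T\Z)^{-1/3}$ on the tile. Then $\varphi_*\in H^1$, and $|\delta_j\varphi_*|\ge c\dist(t,S_j)^{2/3}$ by \eqref{e:fold}. Vertical stability gives
\begin{equation}\label{e:hardy}
\int k_j\dist(t,S_j)^{4/3}\,dt\le C_N .
\end{equation}
By H\"older's inequality, $\int_Yr_j^{-1}\le C\bigl(\int_Y\dist(t,S_j)^{-2/3}\bigr)^{2/3}$ for every measurable $Y\subset[0,2\pi]$.

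(2) The function $r_j$ is a distance between two bodies, so $\|r_j'\|_{L^2}\le2\sqrt M$. Now \eqref{e:hardy} bounds $\int_0^{d/2}(r_j(t)+2\sqrt{Ms})^{-3}ds$, and this integral tends to infinity as $r_j(t)\to0$.

(3) Test with the even function given by $\varphi(t_n\pm s)=\pm\psi(s)/2$ for $0\le s\le T/2$, and by zero on the rest of the tile. Then $\int\varphi'^2=\int_0^{T/2}\psi'^2$, and the mirror pair alone contributes $\int_0^{T/2}2\psi^2|\rho|^{-3}$ to $B_u(\varphi)$.
\end{proof}

\subsection{Summary}
Vertical stability bounds the potential and makes null functions strictly monotone. It allows collisions only between mirror images, and only at nodes. In particular all collisions are binary.

\section{Reduction to the Nodes}\label{s:red}

Fix a type $\xi$, and let $X_\eta=\{u\in X:\eta(u)=\eta\}$. For $\eta\in O_\xi$ we define
\[
F(\omega,\eta)=\inf_{X_\eta}\A_\omega .
\]
The space $X_\eta$ contains collision-free loops, for example those with $z=\cos t$. By Lemma~\ref{l:coer} and Fatou's lemma the infimum is attained. We call the loops that attain it \emph{node minimizers}.

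\begin{lemma}\label{l:stab}
Every node minimizer is vertically stable and collision-free.
\end{lemma}

\begin{proof}
Given an even $\varphi$, let $z_\epsilon$ be even with $z_\epsilon'=-(z'^2+\epsilon^2\varphi'^2)^{1/2}$ on the tile. By \eqref{e:fold} and Minkowski's inequality,
\[
(\delta_jz_\epsilon)^2\ge(\delta_jz)^2+\epsilon^2(\delta_j\varphi)^2 .
\]
Removing the modes in $N\Z$ from $z_\epsilon$ keeps all $\delta_jz_\epsilon$ and does not increase $E_\omega$. We obtain a competitor in $X_\eta$, and hence
\[
\sum_j\int\Bigl(r_j^{-1}-\bigl(r_j^2+\epsilon^2(\delta_j\varphi)^2\bigr)^{-1/2}\Bigr)\le\epsilon^2\int\varphi'^2 .
\]
We divide by $\epsilon^2$ and apply Fatou's lemma to get $Q_u(\varphi)\ge0$. By Lemma~\ref{l:est}(2), $r_j$ can vanish only on $S_j$, where it is positive because $\eta\in O_\xi$.
\end{proof}

It follows that $\bQ_u(u,v)=0$ for all $v\in X_0$. So \eqref{e:eq} holds, except that $y'$ may jump at the times $\pm t_n$. In particular $z$ is zero or a null function. If the node vector of $v\in X$ is the $n$-th unit vector, integration by parts gives
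\begin{equation}\label{e:g}
g_n:=\bQ_u(u,v)=-2\bigl(y'(t_n+)-y'(t_n-)\bigr)=-2\rho'(0+)\cdot\ey .
\end{equation}

The next lemma shows that vertical stability also controls the horizontal variations that fix the nodes. It holds for every speed of the frame.

\begin{lemma}\label{l:hor}
Let $u$ be vertically stable and $v=(\varphi,0)\in X_0$. Then $\bQ_u(v)\ge0$. Equality implies $\varphi=0$ if $0<\omega<N$, and $\im\varphi=0$ if $\omega=0$.
\end{lemma}

\begin{proof}
Let $d(t)=\dist(t,\tau\Z)$, so that $d'=\pm1$, and set
\[
\psi=e^{-i\omega d}\,(\re\varphi+i\,d'\im\varphi).
\]
The jumps of $d'$ lie in $T\Z$, where $\im\varphi=0$. Thus $\psi$ is an even, complex-valued $H^1$ function. We have $|\psi'|=|\varphi'-i\omega\varphi|$. Since $d$ is $\tau$-periodic, we also have $|\delta_j\psi|=|\delta_j\varphi|$. Therefore
\[
\bQ_u(v)=Q_u(\re\psi)+Q_u(\im\psi)\ge0 .
\]
In case of equality, Proposition~\ref{p:mp} gives $\psi=c_1+c_2\zeta$, with complex constants $c_1,c_2$ and a real, strictly monotone $\zeta$. The values $\psi(0),\psi(2T)$ are real, and $\psi(T),\psi(3T)$ lie in $e^{-i\omega T}\R$. So $c_2$, and then $c_1$, belongs to $\R\cap e^{-i\omega T}\R$. This set is $\{0\}$ for $0<\omega<N$ and $\R$ for $\omega=0$.
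\end{proof}

Let $\Min(\omega,\eta)$ be the set of node minimizers whose height $z$ is non-increasing. It is not empty, since we may replace $z$ by $-z$.

\begin{proposition}\label{p:red}
For $(\omega,\eta)\in[0,N]\times O_\xi$ the following hold.
\begin{enumerate}
\item $\Min(\omega,\eta)$ is one loop if $0<\omega<N$, and a loop or an arc of loops if $\omega\in\{0,N\}$. Its elements have the same distances $r_j$ and the same vector $g=g(\omega,\eta)$.
\item If $K\subset[0,N]\times O_\xi$ is a continuum, then so is $\{(\omega,u):u\in\Min(\omega,\eta),\ (\omega,\eta)\in K\}$.
\item The map $g$ is continuous, and $g=\nabla_\eta F$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $u,\tilde u\in\Min(\omega,\eta)$. Since $\tilde u-u\in X_0$, we have
\[
\bQ_u(\tilde u)-\bQ_u(u)=\bQ_u(\tilde u-u)\ge0
\]
by Lemmas~\ref{l:stab} and~\ref{l:hor}. By \eqref{e:cal} this number is zero, and the distances agree. For $0<\omega<N$ we conclude that $\tilde w=w$. Then $|\delta_j\tilde z|=|\delta_jz|$, and $\tilde z=z$ by Proposition~\ref{p:mp}.

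For $\omega=0$ we conclude that $\tilde y=y$, which determines $g$. Here also $Q_u(x)=0$. So $x,z,\tilde x,\tilde z$ all vanish, or are multiples of one null function of mean zero. The distances agree, so $\tilde u$ arises from $u$ by a rotation about the $y$-axis. Such rotations preserve $\A_0$ and $\eta$, and hence $\Min(0,\eta)$ is a point or a half circle. The case $\omega=N$ follows by duality.

(2) Perturbing a collision-free minimizer shows that $F$ is upper semicontinuous. Let $(\omega_m,\eta^m)\to(\omega,\eta)$ and $u_m\in\Min(\omega_m,\eta^m)$. By Lemma~\ref{l:coer} a subsequence converges weakly and uniformly. By lower semicontinuity of the action its limit lies in $\Min(\omega,\eta)$. So the set in question is compact. It projects onto $K$ with connected fibres, and is therefore connected.

(3) The expression $\bQ_u(u,v)$ in \eqref{e:g} converges along the subsequences in (2), so $g$ is continuous. Perturbing a minimizer gives
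\[
F(\omega,\eta')\le F(\omega,\eta)+g(\omega,\eta)\cdot(\eta'-\eta)+C|\eta'-\eta|^2,
\]
with $C$ locally uniform. We exchange $\eta$ and $\eta'$ to obtain the claim.
\end{proof}

\section{Global Continuation}\label{s:global}

Critical points of $F(\omega,\cdot)$ are collision-free solutions. To follow them we must understand what happens at the boundary of $O_\xi$.

\subsection{Behaviour near a collision}
Let $u$ be a node minimizer with $E_\omega(u)\le M$. Fix a node, and put $r=|\rho|$. For $|s|\le T/2$ all other bodies keep a fixed distance from the mirror pair, by Lemma~\ref{l:est}(2). Hence on $(0,T/2]$
\begin{equation}\label{e:kep}
\rho''=-\frac{2\rho}{r^3}+f,\qquad |f|\le C,\qquad h:=\frac12|\rho'|^2-\frac2r,\qquad |h|\le C,
\end{equation}
where $C$ depends only on $N$ and $M$. The last bound holds because both $h$ and $h'=\rho'\cdot f$ are bounded in $L^1$. Together with \eqref{e:g} it gives
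\begin{equation}\label{e:gb}
|g_n|\le C\bigl(1+|\eta_n|^{-1/2}\bigr).
\end{equation}

\begin{proposition}\label{p:lim}
Let $u_m\in\Min(\omega_m,\eta^m)$ with $E_{\omega_m}(u_m)\le M$, and let $(\omega_m,u_m)\to(\omega,u)$ uniformly. Suppose that $\eta^m_n\,g_n(\omega_m,\eta^m)\to0$ for every $n$, and that these products are eventually non-negative whenever $\eta_n(u)=0$. Then:
\begin{enumerate}
\item $(\omega,u)$ is a vertically stable solution.
\item If $u$ has a collision, then it has no null function.
\item Either $z\equiv0$, or $u$ is collision-free and $z'<0$ on $(0,\pi)$.
\item If $\omega=0$, then $u$ is a linear chain of type $\xi$. If $\omega=N$, it is one of type $\xi^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma~\ref{l:est}(2), collisions of $u$ occur only at the nodes where $\eta_n(u)=0$. Vertical stability follows from Fatou's lemma. At the other nodes the jumps of $y_m'$ tend to zero, so \eqref{e:eq} holds away from the collisions.

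Let $\eta_n(u)=0$. The jumps of $y'_m$ at $t_n$ and $-t_n$ are opposite. So the centre of mass of the pair has uniformly bounded acceleration, and is $C^1$ in the limit. It remains to study $\rho$. We drop the index $m$ until we pass to the limit.

\smallskip\noindent\textbf{The closest approach.} By \eqref{e:kep} and \eqref{e:g}, the function $P=\rho\cdot\rho'=rr'$ satisfies
\begin{equation}\label{e:P}
P'=\frac2r+\gamma,\qquad|\gamma|\le C,\qquad P(0+)=-\eta_ng_n\le0,
\end{equation}
where $\gamma=2h+\rho\cdot f$. As $r(s)\le r(0)+2\sqrt{Ms}$, we have $P'\ge1/r$ on a fixed interval $(0,s_*]$ for large $m$. Moreover $|P(0+)|\le Cr(0)^{1/2}$, and $r$ decreases while $P\le0$. So $P$ has exactly one zero $s_0\in[0,s_*]$, and both $s_0$ and $r_0:=r(s_0)\le r(0)$ tend to zero.

Pass to a subsequence with $s_0r_0^{-3/2}\to a\in[0,\infty]$. By \eqref{e:kep} we may assume that the functions $\sigma\mapsto\rho(s_0+r_0^{3/2}\sigma)/r_0$ converge on $(-a,\infty)$ to a Kepler parabola $\rho_\infty$ with pericentre at $\sigma=0$.

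Suppose that $a>0$. Then $\rho_\infty$ sweeps an angle greater than $\pi$ on $(-a,\infty)$. So some non-zero linear function $\psi$ of $\rho_\infty$ has two zeros there, and it solves $\psi''+2|\rho_\infty|^{-3}\psi=0$. On a slightly larger compact interval, the Dirichlet form $\int\psi'^2-2|\rho_\infty|^{-3}\psi^2$ takes negative values. For large $m$ this contradicts Lemma~\ref{l:est}(3). Hence $a=0$, and therefore
\begin{equation}\label{e:peri}
\rho(s_0)/r_0\to\xi_n\ey .
\end{equation}

\smallskip\noindent\textbf{The direction of the collision.} Let $\mathbf c=\rho\times\rho'$ be the angular momentum and $\mathbf e=\rho'\times\mathbf c-2\rho/r$ the Laplace vector. By \eqref{e:kep},
\[
|\mathbf c'|\le Cr,\qquad|\mathbf e'|\le Cr|\rho'|\le C .
\]
At $s_0$ we have $\mathbf c\to0$ and $\mathbf e=(r|\rho'|^2-2)\rho/r\to2\xi_n\ey$, by \eqref{e:peri}. We now pass to the limit, which is locally in $C^1$ for $s>0$. The limit satisfies $r'\ge0$, $|\mathbf c(s)|\le Cs\,r(s)$ and $|\mathbf e(s)-2\xi_n\ey|\le Cs$ on $(0,s_*]$. It follows that
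\[
\rho/r=-\xi_n\ey+O(s),\qquad r'^2=4/r+O(1).
\]
Integrating the second relation, we find that
\begin{equation}\label{e:asy}
r=(3s)^{2/3}(1+o(1)),\qquad rP=6s\,(1+o(1))\qquad\text{as }s\downarrow0 .
\end{equation}
So the collision is a bounce.

\smallskip
(2) Suppose that $\eta_n(u)=0$ and that $\varphi$ is a null function, which we take to be increasing. By Proposition~\ref{p:mp},
\begin{equation}\label{e:hopf}
\psi(s):=\varphi(t_n+s)-\varphi(t_n-s)\ge cs\qquad\text{for small }s>0 .
\end{equation}
Fix a small $s_1>0$. On $|t-t_n|\le s_1$ we split $\varphi$ into its even and odd parts about $t_n$. We keep the even part and replace $\psi$ by
\[
\psi_m=\psi(s_1)\max(P_m,0)/P_m(s_1).
\]
This defines an even $H^1$ function $\varphi_m$. Since $\psi$ and $\psi_m$ both increase from $0$ to $\psi(s_1)$, we have $|\varphi_m-\varphi|\le\psi(s_1)$.

Let $J(\psi)=\int_0^{s_1}\psi'^2-2\psi^2r^{-3}$, and let $J_m$ be the same form for $u_m$. These are the contributions of the odd part and the mirror pair to $Q_u$ and $Q_{u_m}$. All other terms that are affected by the change have bounded weights and are supported on a set of measure $O(s_1)$. Applying Fatou's lemma to the rest of $B_{u_m}(\varphi)$, we get
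\begin{equation}\label{e:cmp}
0\le\limsup Q_{u_m}(\varphi_m)\le Q_u(\varphi)-J(\psi)+\limsup J_m(\psi_m)+Cs_1\psi(s_1).
\end{equation}

By \eqref{e:asy}, $2r^{-3}=(\frac29+o(1))s^{-2}\le\frac14s^{-2}$ on $(0,s_1)$. Hardy's identity then gives
\[
J(\psi)\ge\int_0^{s_1}\Bigl(\psi'-\frac\psi{2s}\Bigr)^2+\frac{\psi(s_1)^2}{2s_1}\ge\frac{\psi(s_1)^2}{2s_1}.
\]
For $u_m$, we use \eqref{e:P} and integrate $2P'/r$ by parts:
\[
\int_{s_0}^{s_1}P'^2-\frac{2P^2}{r^3}=\frac{2P(s_1)}{r(s_1)}+\int_{s_0}^{s_1}\gamma P'\le P(s_1)\Bigl(\frac2{r(s_1)}+C\Bigr).
\]
By \eqref{e:asy} this yields $\limsup J_m(\psi_m)\le(\frac13+o(1))\,\psi(s_1)^2/s_1$ as $s_1\to0$. Since $Q_u(\varphi)=0$, inequality \eqref{e:cmp} becomes
\[
\bigl(\tfrac16-o(1)\bigr)\psi(s_1)\le Cs_1^2,
\]
which contradicts \eqref{e:hopf}.

\smallskip
(3) We have $Q_{u_m}(z_m)=0$. The integrands of $B_{u_m}(z_m)$ are at most $1/r_j$, so $B_{u_m}(z_m)\to B_u(z)$ by Lemma~\ref{l:est}(1). By weak lower semicontinuity $Q_u(z)\le0$. So $z$ is zero or a null function, and we apply (2) and Proposition~\ref{p:mp}.

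\smallskip
(4) Let $\omega=0$. Testing with $(x_m,0)\in X_0$ gives $Q_{u_m}(x_m)=O(\omega_m)$. As in (3), $x$ is zero or a null function.

Suppose that $x\equiv z\equiv0$. Then $|\delta_1y|=r_1$ can vanish only on $S_1$, and $\delta_1y$ is even about each point of $S_1$. So $\delta_1y$ does not change sign. This is impossible, because it has mean zero and is not identically zero.

Hence a null function exists. By (2) the loop is collision-free, and by Proposition~\ref{p:mp} it is a linear chain. The case $\omega=N$ follows by duality.
\end{proof}

\subsection{Global families for every type}
For $0<\epsilon\le1$ we add a barrier to $F$,
\[
G_\epsilon(\omega,\eta)=F(\omega,\eta)+\epsilon\sum_n\Bigl(\frac{\eta_n^2}2-\log|\eta_n|\Bigr).
\]
We identify $O_\xi$ with $\R^{N-1}$ through the coordinates $\log|\eta_n|$. As $F\ge0$, the function $G_\epsilon(\omega,\cdot)$ tends to infinity at infinity. Its critical points are given by
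\begin{equation}\label{e:crit}
\eta_n\,g_n(\omega,\eta)=\epsilon(1-\eta_n^2),\qquad n=1,\dots,N-1 .
\end{equation}

\begin{lemma}\label{l:pen}
Let $Z_\epsilon\subset[0,N]\times O_\xi$ be the solution set of \eqref{e:crit}.
\begin{enumerate}
\item $Z_\epsilon$ is compact.
\item Let $\epsilon_m\to0$, and let $K_m\subset Z_{\epsilon_m}$ be continua. Then a subsequence of the sets
\[
\{(\omega,u):u\in\Min(\omega,\eta),\ (\omega,\eta)\in K_m\}
\]
converges to an extended family. Its solutions have the properties in Proposition~\ref{p:lim}.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $B_u(u)=V(u)$, we have $\eta\cdot g=\bQ_u(u,u)=E_\omega(u)-V(u)$. Summing \eqref{e:crit} and using Lemma~\ref{l:est}(1), we obtain
\begin{equation}\label{e:vir}
E_\omega(u)+\epsilon|\eta|^2=V(u)+\epsilon(N-1)\le M,
\end{equation}
where $M$ depends only on $N$.

(1) By \eqref{e:vir}, $\eta$ is bounded on $Z_\epsilon$. By \eqref{e:gb} and \eqref{e:crit} we have $\epsilon(1-\eta_n^2)\le C(|\eta_n|+|\eta_n|^{1/2})$, so each $\eta_n$ stays away from zero.

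(2) The sets are continua by Proposition~\ref{p:red}(2). By \eqref{e:vir} they lie in a fixed compact set once the points at infinity are added. So a subsequence converges to a continuum. By \eqref{e:crit}, Proposition~\ref{p:lim} applies to each of its finite points.
\end{proof}

\begin{theorem}\label{t:global}
Let $N\ge3$ and $\xi\in\{\pm1\}^{N-1}$. There is an extended family $\Cont$ such that:
\begin{enumerate}
\item $\Cont$ projects onto the whole interval $0\le\omega\le N$.
\item Its members with $\omega=0$ are linear chains of type $\xi$, and those with $\omega=N$ are linear chains of type $\xi^*$.
\item Each solution in $\Cont$ is vertically stable and has $\eta(u)\in\overline{O_\xi}$. It is either horizontal, or collision-free with $z'<0$ on $(0,\pi)$.
\item $\Cont$ contains a point at infinity with $\omega=l$ only if $\xi$ is resonant at $l$. For non-resonant $\xi$ it is a family.
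\end{enumerate}
\end{theorem}

\begin{proof}
Let $U$ be a large ball with $Z_\epsilon\subset[0,N]\times U$. By Proposition~\ref{p:red}(3) and Theorems~\ref{t:amann} and~\ref{t:ls}, the set $Z_\epsilon$ contains a continuum that meets both $\omega=0$ and $\omega=N$. Let $\Cont$ be a limit as in Lemma~\ref{l:pen}(2). Then (1) holds. Statement (4) follows from the definition of resonance, and shows that there is no point at infinity over $\omega=0$ or $\omega=N$. Statements (2) and (3) now follow from Proposition~\ref{p:lim}.
\end{proof}

\subsection{Summary}
This proves Theorem~\ref{t:main}(1). A non-horizontal member has exactly one maximum and one minimum of the height in each period, much as the number of spikes is fixed along the branches of \cite{BH}. The maximum principle then forces a mirror pair to pass each other at a definite vertical speed, which is incompatible with a bounce.

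\section{The Regular Polygon}\label{s:poly}

From now on $\xi=(1,\dots,1)$, so that $\xi^*$ alternates. This type is resonant only at $l=1$. Indeed, for $2\le l<N$ the first $n$ with $ln>N$ is less than $N$ and has $\sin(lnT)<0$. Put
\[
\lambda_l=\sum_j\frac{\sin^2(ljT)}{4\sin^3(jT)} .
\]
For $\omega\ne1$, the loop $p_\omega=(\varrho e^{it},0)$ with $(1-\omega)^2\varrho^3=\lambda_1$ solves \eqref{e:eq}. It is the rotating regular $N$-gon. Let $\eta^0=\eta(p_0)\in O_\xi$.

\subsection{Any number of bodies}

\begin{lemma}\label{l:poly}
\begin{enumerate}
\item The minimizers of $\A_0$ on $X$ with node vector in $O_\xi$ are the rotations of $p_0$ about the $y$-axis. The point $\eta^0$ is an isolated critical point of $F(0,\cdot)$.
\item Every solution sufficiently close to the point at infinity $(1,e^{it},0)$ is a polygon $p_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two observations. By \eqref{e:cal}, a collision-free solution with $\bQ_u\ge0$ minimizes $\A_\omega$ on $X$, and any other minimizer lies in the kernel of $\bQ_u$ and has the same distances. Next, a form that is positive definite on a hyperplane and has a non-trivial kernel is non-negative, and its kernel is a line.

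(1) For $u=p_0$ the form $\bQ_u$ is diagonal in the Fourier basis, with entries proportional to $l^2-\lambda_l/\lambda_1$. They vanish for $|l|=1$. They are positive for $|l|\ge2$, because $|\sin l\theta|<|l|\sin\theta$ on $(0,\pi)$. So the minimizers have $(x,y,z)=(c_1\cos t,c_2\sin t,c_3\cos t)$ with $c_1^2+c_3^2=c_2^2=\varrho^2$. This is the first claim, which is also contained in \cite{BT}.

Let $\eta$ be a critical point near $\eta^0$, and let $u\in\Min(0,\eta)$. By Proposition~\ref{p:red} its weights are uniformly close to those of $p_0$. So $Q_u$ is positive definite on the odd functions orthogonal to $\sin t$. Its kernel contains $y$, hence $Q_u\ge0$ on all odd functions. With vertical stability this gives $\bQ_u\ge0$. Thus $u$ is a minimizer, and $\eta=\eta^0$.

(2) For such a solution $\omega$ is close to $1$ and all distances are large. Hence $\bQ_u$ is positive definite on the loops without the mode $e^{it}$. So $\bQ_u\ge0$, with kernel $\R u$. This excludes $\omega=1$, where $\bQ_u(e^{it},0)<0$. The same reasoning applies to $p_\omega$. Both loops are therefore minimizers, and $u=\pm p_\omega$. The sign is positive, since $u/\|u\|_\infty$ is close to $(e^{it},0)$.
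\end{proof}

\begin{theorem}\label{t:poly}
For every $N\ge3$ there is a family, with property (3) of Theorem~\ref{t:global}, that contains a rotating regular $N$-gon and one of the following:
\begin{enumerate}
\item[(i)] a linear chain of the alternating type, at $\omega=N$;
\item[(ii)] a linear chain of type $(1,\dots,1)$ that is not a rotating regular polygon, at $\omega=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $U$ be a small ball around $\eta^0$ whose closure contains no other critical point of $F(0,\cdot)$. By Lemma~\ref{l:poly}(1) and Theorem~\ref{t:amann}, the gradient of $F(0,\cdot)$ has degree one on $U$. For small $\epsilon$ the same holds for $G_\epsilon(0,\cdot)$. We apply Theorem~\ref{t:ls} and then Lemma~\ref{l:pen}(2).

The resulting extended family contains a solution with $\omega=0$ and node vector in $\overline U$. This vector is critical, so the solution is a rotation of $p_0$. The extended family also contains a linear chain $u_*$, either at $\omega=N$, or at $\omega=0$ with $\eta(u_*)\notin U$. A rotating regular polygon that is a chain of type $\xi$ traverses its circle once, and so has node vector $\eta^0$. Thus (i) or (ii) holds.

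If the point at infinity does not occur, we are done. Otherwise take a large $L$, and consider the component of $u_*$ in the part of the extended family where $\|u\|_\infty\le L$. It is a family, and it contains a solution of norm $L$. This solution is a polygon by Lemma~\ref{l:poly}(2).
\end{proof}

This proves Theorem~\ref{t:main}(2).

\subsection{Four bodies}
Let $N=4$, so that $T=\pi/4$. The super-eight has type $(1,-1,1)$ and the additional symmetry
\begin{equation}\label{e:anti}
u(t+\pi)=-u(t).
\end{equation}
The map $u\mapsto-u(\cdot+\pi)$ preserves $X$, the action and the monotonicity of $z$, and it exchanges $\eta_1$ and $\eta_3$. So critical points of $G_\epsilon$ on the subspace $\eta_1=\eta_3$ solve \eqref{e:crit}. For such $\eta$, every loop in $\Min(\omega,\eta)$ satisfies \eqref{e:anti}. This follows from uniqueness if $0<\omega<4$. At the endpoints it holds for one loop by continuity, and then for its rotations.

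We repeat the proof of Theorem~\ref{t:poly} on this subspace, and obtain a family $\Cont_4$ whose members satisfy \eqref{e:anti}. The bodies now form a parallelogram $\pm a,\pm b$, where $a=q_0$ and $b=q_1$. Put
\[
k_a=|2a|^{-3},\qquad k_b=|2b|^{-3},\qquad k_\pm=|a\pm b|^{-3}.
\]
For a function with $\varphi(t+\pi)=-\varphi(t)$ and for $0\le s\le T$, we write $\varphi_a(s)=\varphi(s)$, $\varphi_b(s)=\varphi(s+\frac\pi2)$ and $\varphi_\pm=\varphi_a\pm\varphi_b$. Even functions correspond to the pairs with $\varphi_b(0)=\varphi_+(T)=0$. Odd functions correspond to the pairs with $\varphi_a(0)=\varphi_-(T)=0$. In both cases
\begin{equation}\label{e:Q4}
Q_u(\varphi)=4\int_0^T\varphi_a'^2+\varphi_b'^2-2k_a\varphi_a^2-2k_b\varphi_b^2-k_-\varphi_-^2-k_+\varphi_+^2 .
\end{equation}
The associated linear system is
\begin{equation}\label{e:lin}
\varphi_a''=-2k_a\varphi_a-k_-\varphi_--k_+\varphi_+,\qquad
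\varphi_b''=-2k_b\varphi_b+k_-\varphi_--k_+\varphi_+ .
\end{equation}
Every inertial coordinate of $(a,b)$ solves it.

\begin{lemma}\label{l:square}
Every member of $\Cont_4$ with $\omega=0$ is a rotating square.
\end{lemma}

\begin{proof}
Such a member is collision-free and vertically stable. We rescale $s$ and the weights so that $T=1$. The even test pair $(1,-s)$ gives
\begin{equation}\label{e:bud}
\int_0^12k_a+2k_bs^2+k_-(1+s)^2+k_+(1-s)^2\le1 .
\end{equation}
The pairs $(0,\psi)$ and $(\psi,\psi)$ with $\psi\in H_0^1$ show that $-\partial_s^2-2k_b$ and $-\partial_s^2-2k_+$ are non-negative under Dirichlet conditions. Hence their solutions with value $0$ and slope $1$ at $\sigma$ lie between $0$ and $s-\sigma$ for $\sigma\le s\le1$.

\smallskip\noindent\textbf{An initial value problem.} Let $\varphi$ solve \eqref{e:lin} with $\varphi_a(0)=\varphi_b(0)=\varphi_b'(0)=0$ and $\varphi_a'(0)=1$. We claim that $\varphi_-(1)\ne0$.

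Let $\mu$ be the supremum of $|\varphi_\pm(s)|/s$, so that also $|\varphi_a|\le\mu s$. We use variation of constants, then the inequality $4(1-s)\sigma(s-\sigma)\le s^2(1-\sigma)^2$, and then \eqref{e:bud}:
\[
|\varphi_b(s)|\le\mu\int_0^s(s-\sigma)\sigma(k_-+k_+)\,d\sigma\le\frac{\mu s^2}{4(1-s)} .
\]
Since $s-\sigma\le s(1-\sigma)$ and $8\sigma(1-\sigma)\le(1+\sigma)^2$, a second use of \eqref{e:bud} gives
\[
\int_0^s(s-\sigma)\bigl(2k_a|\varphi_a|+2k_b|\varphi_b|+2k_-|\varphi_-|\bigr)\,d\sigma\le\frac{\mu s}4 .
\]
We insert this into
\[
\varphi_+''+2k_+\varphi_+=-2k_a\varphi_a-2k_b\varphi_b,\qquad
\varphi_-''=-2k_-\varphi_--2k_a\varphi_a+2k_b\varphi_b,
\]
and find $|\varphi_+|\le s+\mu s/4$ and $|\varphi_--s|\le\mu s/4$. Thus $\mu\le\frac43$ and $\varphi_-(1)\ge\frac23$.

\smallskip\noindent\textbf{The form on the nodes.} By Proposition~\ref{p:mp}, the form \eqref{e:Q4} is positive definite on pairs that vanish at both ends. So \eqref{e:lin} has unique solutions $\varphi^1,\varphi^2$ with
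\[
\varphi^1(0)=(0,0),\quad\varphi^1(1)=(1,1),\qquad\varphi^2(0)=(0,1),\quad\varphi^2(1)=(0,0).
\]
Let $\Lambda$ be the matrix of $Q_u$ in this basis. Integration by parts gives $\Lambda_{12}=-4(\varphi^1_b)'(0)$, which is not zero by the claim. All of this remains true if the weights are multiplied by a number $\theta\in[0,1]$. For $\theta=0$ we have $\Lambda_{12}=-4$. By continuity $\Lambda_{12}<0$ for $\theta=1$.

The positive vector $(\eta_1,\eta_2)$ lies in the kernel of $\Lambda$, and so $\Lambda\ge0$. It follows that $Q_u\ge0$ on odd pairs, and hence that $\bQ_u\ge0$ on all loops satisfying \eqref{e:anti}. Now \eqref{e:cal} gives $\A_0(p_0)\ge\A_0(u)$, and Lemma~\ref{l:poly}(1) applies.
\end{proof}

\begin{lemma}\label{l:nocol}
No member of $\Cont_4$ has a collision.
\end{lemma}

\begin{proof}
Suppose that one does. By Proposition~\ref{p:lim} it is horizontal and has no null function. Either $b(0)=0$ or $(a+b)(T)=0$. In the first case we put $(\alpha,\beta)=(a,-b)$. In the second we put $(\alpha,\beta)(s)=\frac1{\sqrt2}(a-b,a+b)(T-s)$. The symmetries, the bounce and \eqref{e:lin} give the same three properties in both cases.
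\begin{enumerate}
\item[(a)] $\beta(0)=0\ne\alpha(0)$. Both $\alpha'(0)$ and the limit of $\beta/|\beta|$ at $s=0$ are orthogonal to $\alpha(0)$.
\item[(b)] There is a unit vector $\nu$ such that at $s=T$ we have $0\ne\alpha+\beta\parallel\nu$, $\alpha-\beta\perp\nu$ and $(\alpha+\beta)'\perp\nu$. If $\alpha(T)\ne\beta(T)$, then also $(\alpha-\beta)'\parallel\nu$.
\item[(c)] $\alpha''-\kappa\beta\parallel\alpha$ and $\beta''-\kappa\alpha\parallel\beta$, where $\kappa$ is a positive constant times $|\alpha-\beta|^{-3}-|\alpha+\beta|^{-3}$. In particular $\kappa$ has the sign of $\alpha\cdot\beta$.
\end{enumerate}

\smallskip\noindent\textbf{Both vectors stay in a half-plane.} By (a) and (b), the pair $(a\cdot\nu,b\cdot\nu)$ defines a non-constant even function $\varphi$. Let $\chi$ be even with $\chi(t+\pi)=-\chi(t)$. Integration by parts in \eqref{e:Q4} gives
\[
Q_u(\varphi,\chi)=-4\bigl(\alpha'(0)\cdot\nu\bigr)\,\ell(\chi),
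\]
where $\ell(\chi)=\chi(0)$ in the first case and $\ell(\chi)=\sqrt2\,\chi(T)$ in the second. A collision contributes no boundary term, since the relative velocity is $O(s^{-1/3})$ and the matching component of $\chi$ is $O(s^{1/2})$. The $\pi$-periodic part of a general even test function is $Q_u$-orthogonal to $\varphi$.

As $\varphi$ is not a null function, we can orient $\nu$ so that $\alpha'(0)\cdot\nu<0$. Then $Q_u(\varphi,\chi)\ge0$ for all non-increasing $\chi$, and $\varphi$ is strictly monotone by Proposition~\ref{p:mp}. It decreases, because $Q_u(\varphi)\ge0$. In both cases this means that $\alpha\cdot\nu>0$ on $[0,T]$ and $\beta\cdot\nu>0$ on $(0,T]$.

\smallskip\noindent\textbf{They turn away from each other.} Let $\vartheta_\alpha,\vartheta_\beta\in(-\frac\pi2,\frac\pi2)$ be the polar angles measured from $\nu$. Let $c_\alpha=\alpha\times\alpha'$ and $c_\beta=\beta\times\beta'$. By (c),
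\[
c_\alpha'=-c_\beta'=\kappa\,\alpha\times\beta .
\]
By (a) and $\alpha'(0)\cdot\nu<0$, we can orient the plane so that $\vartheta_\alpha(0)<0$ and $c_\alpha(0)<0$. The angle $\Delta=\vartheta_\beta-\vartheta_\alpha$ is less than $\pi$, and $\Delta(0+)=\frac\pi2$ by (a). Its derivative is
\[
\Delta'=c_\beta/|\beta|^2-c_\alpha/|\alpha|^2 .
\]
Near $s=0$ we have $\kappa=O(|\beta|)$ and $c_\beta(0+)=0$, so $c_\beta=O(s|\beta|^2)$. Hence $\Delta'(0+)>0$. As long as $\Delta>\frac\pi2$ we have $\kappa<0<\alpha\times\beta$. Then $c_\alpha$ decreases and $c_\beta$ increases, so $\Delta'$ remains positive. This therefore continues up to $s=T$, where we obtain $\alpha\ne\beta$ and $c_\alpha<0<c_\beta$. But (b) gives at $s=T$
\[
2(c_\alpha-c_\beta)=(\alpha+\beta)\times(\alpha-\beta)'+(\alpha-\beta)\times(\alpha+\beta)'=0,
\]
a contradiction.
\end{proof}

\begin{theorem}\label{t:four}
For $N=4$ there is a family of collision-free solutions that contains a rotating square and a linear chain of type $(1,-1,1)$ with the symmetry \eqref{e:anti}.
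\end{theorem}

\begin{proof}
Take $\Cont_4$. Lemma~\ref{l:square} excludes alternative (ii) of Theorem~\ref{t:poly}, and Lemma~\ref{l:nocol} excludes collisions. Duality preserves \eqref{e:anti}, because $N$ is even.
\end{proof}

This completes the proof of Theorem~\ref{t:main}.

\section{Discussion and future directions}

A choreography has an even height function, and so the vertical interaction can be folded onto a single tile. Non-negativity of the folded form bounds the potential. It also makes the minimizer with given nodes unique, which leaves a problem in $N-1$ variables. The maximum principle then keeps non-horizontal solutions away from collisions, and flattens the two ends of each family into planar chains.

Three questions remain open here. First, we do not know whether $F(\omega,\cdot)$ can have more than one critical point in $O_\xi$. For this reason the chains at the ends of our families are identified by their type, symmetry and monotonicity only. We have not shown that they coincide with the minimizers of \cite{Yu1,Shi}, or with the orbit of \cite{KZ}. Second, we expect that alternative (ii) of Theorem~\ref{t:poly} never occurs, but we have removed it only for four bodies. Third, outside Theorem~\ref{t:four} we have not decided whether horizontal bounces actually occur. Yu suspects that collisions cannot always be avoided for minimizers \cite{Yu2}. By Proposition~\ref{p:lim}(2), a bounce in our families is possible only where the vertical form has no null function.

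\end{document}
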